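\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\uu}{\mathbf{u}}

\title{On $3$-manifolds with bounded mass and $L^2$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an asymptotically flat $3$-manifold with non-negative scalar curvature and $\int_M|\Rm|^2\leq 1$. Answering a question of Yau, Dong and Song proved that $M$ is bilipschitz to $\R^3$ when its mass is small enough. We remove the smallness assumption: either $M$ contains a closed minimal surface, or it is bilipschitz to $\R^3$ with a constant controlled by the mass alone. We also prove that the first alternative requires the mass to be at least $64\pi/5$, and that this is the exact threshold in Yau's problem. For initial data without closed minimal surfaces, it follows that the mass can replace the volume radius in the bounded $L^2$-curvature theorem of general relativity.
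\end{abstract}

\maketitle

\section{Introduction}

By the Positive Mass Theorem of Schoen and Yau \cite{SY79}, a complete asymptotically flat $3$-manifold with non-negative scalar curvature has positive ADM mass, unless it is the Euclidean space. One would like to know how much of the geometry is controlled by the mass. Yau raised this question in the presence of an $L^2$-bound on the curvature.

\begin{prob}[{\cite[Problem 17]{Yau93}}]\label{yau}
Let $(M,g)$ be a complete asymptotically flat $3$-manifold with non-negative scalar curvature, scaled so that $\int_M|\Rm|^2=1$. Does a small mass force $M$ to be diffeomorphic to $\R^3$, with $g$ uniformly equivalent to the Euclidean metric?
\end{prob}

Dong and Song \cite{DS26} recently showed that the answer is yes, and that the bilipschitz constant tends to $1$ as the mass tends to $0$. Small mass has also been studied under pointwise curvature bounds \cite{BF02,Cor05,BX26}. Without any curvature bound, it gives closeness to the Euclidean space outside a region with small boundary. This is due to Dong and Song \cite{DS25} in dimension three, and to Wang and Zhang \cite{WZ26} in all dimensions.

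These results leave two questions open. How small does the mass have to be, and does it still control the geometry when it is large? The main difficulty is collapsing. An integral curvature bound gives compactness only when the volumes of balls are bounded from below \cite{Yang92}, and in \cite{DS26} that lower bound comes from closeness to $\R^3$. For large mass there is no such closeness.

Our main theorem says that the conclusion of Problem \ref{yau} holds for \emph{every} value of the mass, as long as there is no horizon. We call $(M,g)$ \emph{horizon-free} if it contains no closed embedded minimal surface.

\begin{thm}\label{main}
For any $p>\frac32$ and any $m_0>0$, there is a constant $L=L(p,m_0)$ with the following property. Let $(M,g)$ be a complete, horizon-free, asymptotically flat $3$-manifold with non-negative scalar curvature, such that
\[
m(g)\leq m_0,\qquad \int_M|\Rm|^p\leq 1 .
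\]
Then there is a diffeomorphism $\phi:M\to\R^3$ with $L^{-2}g\leq\phi^*g_{\mathrm{Eucl}}\leq L^2g$. Moreover, the $W^{2,p}$-harmonic radius of $g$ is everywhere at least $L^{-1}$.
\end{thm}

In particular, these manifolds form a precompact class in the pointed $C^\alpha$-topology. The second theorem determines exactly when a horizon can appear. Our convention is $|\Rm|^2=R_{ijkl}R^{ijkl}$. The \emph{$\R P^3$-geon} is the quotient of the two-ended Schwarzschild manifold by the free involution that exchanges the ends and is antipodal on the horizon. It is diffeomorphic to $\R P^3$ minus a point.

\begin{thm}\label{sharp}
Let $\frac32\leq p\leq3$. Let $(M,g)$ be a complete asymptotically flat $3$-manifold with non-negative scalar curvature which is not horizon-free. Then the mass of each end satisfies
\[
m(g)^{2p-3}\int_M|\Rm|^p\ \geq\ 32\pi\Big(\frac38\Big)^{p/2}\int_0^1w^{-1/2}(1-w)^{3p-4}\,dw .
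\]
Equality holds for the $\R P^3$-geon and, if $p>\frac32$, for no other manifold.
\end{thm}

For $p=2$ the right-hand side is $64\pi/5$. The two theorems therefore give the optimal answer to Problem \ref{yau}.

\begin{cor}
There is a universal constant $L$ such that every complete asymptotically flat $3$-manifold with non-negative scalar curvature, $\int_M|\Rm|^2\leq1$ and
\[
m(g)<\frac{64\pi}{5}
\]
is diffeomorphic to $\R^3$ by an $L$-bilipschitz map. This fails for $m(g)=64\pi/5$.
\end{cor}

\begin{rmk}
Theorem \ref{main} is false with horizons, even on $\R^3$. The metrics $(1+(|x|^2+\epsilon^2)^{-1/2})^4g_{\mathrm{Eucl}}$ have positive scalar curvature, mass $2$ and bounded $L^2$-curvature. As $\epsilon\to0$, the sphere $\{|x|=1\}$ has bounded area and encloses unbounded volume. We do not study the region outside a non-empty horizon here, and our constant $L$ is not explicit.
\end{rmk}

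The exponent $p=2$ is the relevant one for the Einstein vacuum equations. The bounded $L^2$-curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS15} controls the maximal foliation of the development of asymptotically flat maximal data $(M,g,k)$. It does so for a time that depends only on $\|\Ric\|_{L^2}$, $\|\nabla k\|_{L^2}$ and a lower bound for $\inf_{x\in M,\,r\leq1}r^{-3}\Vol B(x,r)$. Such data have scalar curvature $|k|^2\geq0$, and $|\Rm|\leq2|\Ric|$ in dimension three. So Theorem \ref{main}, after rescaling, replaces the volume assumption by a conserved quantity.

\begin{cor}
For horizon-free initial data, the time of existence and the estimates in the bounded $L^2$-curvature theorem depend only on upper bounds for $m(g)$, $\|\Ric\|_{L^2}$ and $\|\nabla k\|_{L^2}$.
\end{cor}

Let us outline the proof of Theorem \ref{main}. We probe $M$ with boundaries that minimize area up to a volume term. Where $M$ is collapsed, such a boundary looks like a flat cylinder or a flat torus. We deduce that stable spheres of bounded area avoid the collapsed part of $M$. Next, suppose that a surface of bounded area encloses a huge volume. The mass bound then produces stable spheres with very small mean curvature. Each of them carries a definite amount of curvature, so in a limit they belong to a compact isolated family of area minimizers. Such a family survives perturbation, and this yields a horizon. Hence bounded area encloses bounded volume. Finally, if $M$ were collapsed at a point, we could now find an isoperimetric surface with no spherical component, whose second variation contradicts the sign of the scalar curvature. Once collapsing is excluded, the map $\phi$ is obtained by modifying the harmonic map of \cite{BKKS22,DS25} on finitely many balls.

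Several ingredients come from earlier work. The idea that stable minimal surfaces and a scalar curvature bound obstruct collapsing under integral curvature bounds is due to Reiris \cite{Rei10}, who studied collapse at finite distance. Our test functions on surfaces are of the type used there and in \cite{Pog81,Cas06}. We also use the flat local models of \cite{CG90}, Gromov's $\mu$-bubbles \cite{Gro23}, the second variation of the isoperimetric profile \cite{BP86,Bray97}, and the persistence of isolated minimizers as in \cite{KS89}. Theorem \ref{sharp} rests on the weak inverse mean curvature flow \cite{HI01}; see \cite{HK24} for another use of the Gauss--Bonnet formula along this flow to detect curvature.

\section{Preliminaries}

We fix $p>\frac32$ and $0<\alpha<\min\{1,2-\frac3p\}$. We write $|\Sigma|$ for the area of a surface and $|\partial\Omega|$ for the perimeter of a set. A map is called $L$-bilipschitz if its differential is. Unless stated otherwise, the positive constants $c,C$ depend only on $p$ in Sections 2 and 3, and only on $p$ and $m_0$ afterwards.

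\subsection{Metrics with bounded $L^p$-curvature}\label{sec:Lp}

The following results are due to Yang \cite{Yang92} and Petersen--Wei \cite{PW97}; see also \cite[Section 2.1]{DS26}.

\begin{thm}\label{ypw}
Let $(M,g)$ be a complete $3$-manifold, let $x\in M$ and $s>0$, and set $e(s)=s^{2p-3}\int_M|\Rm|^p$.
\begin{enumerate}
\item For each $\eta>0$ there is $c(\eta,p)>0$ such that if $\Vol B(x,s)\geq\eta s^3$ and $e(s)\leq c(\eta,p)$, then the $W^{2,p}$-harmonic radius at $x$ is at least $c(\eta,p)s$.
\item For $0<r<s$,
\[
\big(s^{-3}\Vol B(x,s)\big)^{\frac1{2p}}\leq\big(r^{-3}\Vol B(x,r)\big)^{\frac1{2p}}+Ce(s)^{\frac1{2p}} .
\]
\end{enumerate}
\end{thm}

Until the proof of Theorem \ref{sharp}, the manifolds $M$ and $M_i$ are complete, connected, non-compact and orientable, and satisfy $\int|\Rm|^p\leq1$.

We use the standard compactness theorem \cite{And90,Pet97} in the following form. Suppose that sets $Z_i\subset M_i$ are covered by a bounded number of balls of bounded radius, and that the harmonic radius is uniformly bounded below on $Z_i$. By Theorem \ref{ypw}(2), boundedly many harmonic charts cover $Z_i$. After passing to a subsequence, there are a manifold $N$ with a $C^\alpha$-metric $g_\infty$, a compact set $Z\subset N$, and embeddings $\psi_i$ of $N$ into the $1$-neighborhood of $Z_i$, such that
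\begin{equation}\label{cg}
Z_i\subset\psi_i(Z),\qquad \psi_i^*g_i\to g_\infty\ \text{ in }C^\alpha_{loc}(N).
\end{equation}
Here $N$ may be disconnected and incomplete, and the $\psi_i$ are uniformly $C^{1,\alpha}$ in harmonic charts. If the curvature tends to $0$ in $L^p$ on $\psi_i(N)$, then $g_\infty$ is flat.

\begin{defn}
The \emph{volume radius} $\rho(x)$ is the largest $r\in(0,1]$ such that $\Vol B(y,s)\geq\frac{2\pi}3s^3$ whenever $d(x,y)+s\leq r$.
\end{defn}

The function $\rho$ is $1$-Lipschitz. By Theorem \ref{ypw}(1), the harmonic radius at $x$ is at least $c\rho(x)$.

\begin{lem}\label{blowup}
Suppose that $x_i\in M_i$ and $r_i=\rho(x_i)\to0$. Then a subsequence of $(M_i,r_i^{-2}g_i,x_i)$ converges in the pointed $C^\alpha$-topology to a complete, non-compact, orientable flat manifold $(X,x_\infty)$. We have $\Vol B(x_\infty,1)\geq\frac{2\pi}3$, and the injectivity radius of $X$ is somewhere less than $2$. In particular, the soul of $X$ has dimension $1$ or $2$.
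\end{lem}

\begin{proof}
After rescaling, the curvature tends to $0$ in $L^p$ and $\Vol B(x_i,1)\geq\frac{2\pi}3$. Theorem \ref{ypw} then bounds the harmonic radius from below at any bounded distance from $x_i$, which gives the flat limit. Suppose that all balls of radius $2$ in $X$ were Euclidean. By Theorem \ref{ypw}(2), for large $i$ we would have $\Vol B(y,s)\geq\pi s^3$ for all $y\in B(x_i,2)$ and $s\leq2$. This would give $\rho(x_i)\geq2r_i$, which is absurd.
\end{proof}

\subsection{ADM mass and harmonic maps}\label{sec:mass}

As in \cite{DS26}, an asymptotically flat manifold is smooth, connected, orientable and without boundary, and its scalar curvature $R$ is integrable. Outside a compact set it consists of finitely many ends, each a copy of $\R^3$ minus a ball, on which $|\partial^l(g_{ij}-\delta_{ij})|=O(|x|^{-\sigma-|l|})$ for $|l|\leq2$ and some $\sigma>\frac12$. The mass of an end is
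\[
m(g)=\lim_{r\to\infty}\frac1{16\pi}\int_{\{|x|=r\}}\sum_{i,j}(\partial_ig_{ij}-\partial_jg_{ii})\frac{x^j}{r}.
\]
By \cite[Lemma 4.1]{HI01}, each end lies in an \emph{exterior region} $M_{ext}$, whose interior is an open subset of $M$. It is diffeomorphic to $\R^3$ minus finitely many balls, its boundary is minimal, and it contains no other closed minimal surface. The boundary is empty exactly when $M$ is horizon-free, and in that case $M=M_{ext}\cong\R^3$.

The next statement is \cite[Proposition 4.13 and (27)]{DS25}, in the form recorded in \cite[Section 2.2]{DS26}, together with the mass inequality of \cite{BKKS22}. It is stated there for small mass, and the general case follows by rescaling.

\begin{thm}\label{ds}
For each $m_0$ there is $A_0\geq1$ such that the following holds. Let $M$ be asymptotically flat and horizon-free, with $R\geq0$ and $m(g)\leq m_0$. Then there are a closed smooth domain $E\subset M$ with bounded complement and a proper harmonic map $\uu=(u^1,u^2,u^3):M\to\R^3$ such that
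\begin{enumerate}
\item $|\partial E|\leq A_0$;
\item $\uu|_E$ is a diffeomorphism onto its image, and $|\langle\nabla u^k,\nabla u^l\rangle-\delta_{kl}|\leq\frac1{100}$ on $E$;
\item $\int_M|\nabla^2u^k|^2/|\nabla u^k|\leq16\pi m_0$ for each $k$.
\end{enumerate}
\end{thm}

Let $\Omega\subset M$ have finite volume. The Euclidean isoperimetric inequality, applied to $\uu(\Omega\cap E)$, gives
\begin{equation}\label{coarse}
\Vol(\Omega)\leq\Vol(M\setminus E)+C(|\partial\Omega|+A_0)^{3/2}.
\end{equation}
Note that Theorem \ref{ds} gives no bound on $\Vol(M\setminus E)$.

\subsection{Almost minimizing boundaries}

\begin{defn}
Let $\lambda\geq0$. A set $\Omega$ of locally finite perimeter in a Riemannian $3$-manifold $N$ is \emph{$\lambda$-minimizing} if
\[
|\partial\Omega\cap U|\leq|\partial\Omega'\cap U|+\lambda\Vol(\Omega\triangle\Omega')\qquad\text{whenever }\Omega\triangle\Omega'\Subset U\Subset N .
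\]
\end{defn}

The regularity theory of such sets only requires a H\"older continuous metric \cite{DuS02,Sim22}. In dimension three there are no singular points, and the density estimates and the $\epsilon$-regularity theorem give the following.

\begin{thm}\label{reg}
Let $g_i\to g_\infty$ in $C^\alpha_{loc}(N)$, and let $\Omega_i$ be $\lambda_i$-minimizing for $g_i$, with $\lambda_i\to\lambda<\infty$. Then a subsequence converges in $L^1_{loc}$ to a set $\Omega$ which is $\lambda$-minimizing for $g_\infty$. All the boundaries are embedded $C^1$-surfaces, and $\partial\Omega_i\to\partial\Omega$ locally as $C^1$-graphs, with multiplicity one.
\end{thm}

By scaling and compactness, it follows that the intrinsic balls of the boundary of a $\lambda$-minimizing set $\Omega\subset M$ satisfy
\begin{equation}\label{density}
|B^{\partial\Omega}(x,r)|\geq cr^2\qquad\text{for }r\leq\min\{\rho(x),\lambda^{-1}\}.
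\end{equation}

\begin{lem}\label{exist}
Let $M$ be asymptotically flat with one end. Let $\Phi$ be a bounded concave Lipschitz function on $[0,\infty)$ with $0\leq\Phi(v)\leq v^{2/3}$, and let $h\in C_c^\infty(M)$. Then
\[
\Omega\mapsto|\partial\Omega|-\Phi(\Vol(\Omega))-\int_\Omega h
\]
has a minimizer among sets of finite volume. Every minimizer is bounded and $(\mathrm{Lip}\,\Phi+\sup|h|)$-minimizing.
\end{lem}

\begin{proof}
A minimizing sequence $\Omega_j$ has bounded perimeter, and hence bounded volume. We may assume that $\Omega_j\to\Omega$ in $L^1_{loc}$ and that $\Vol(\Omega_j)\to\Vol(\Omega)+v$, with $v\geq0$. By the coarea formula, we can cut $\Omega_j$ along a large coordinate sphere which meets it in arbitrarily small area. The Euclidean isoperimetric inequality for the outer piece gives $\liminf|\partial\Omega_j|\geq|\partial\Omega|+v^{2/3}$. By concavity, $\Phi(\Vol(\Omega)+v)\leq\Phi(\Vol(\Omega))+v^{2/3}$. So $\Omega$ is a minimizer. The minimizing property is immediate, and boundedness follows from \eqref{density} since $\inf_M\rho>0$.
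\end{proof}

If $\Phi$ is smooth near $\Vol(\Omega)$, then the boundary of a minimizer is smooth, with mean curvature $H=\Phi'(\Vol(\Omega))+h$. Let $K$ be its Gauss curvature, $\mathrm{II}$ its second fundamental form and $\nu$ its outer normal. When $R\geq0$, the Gauss equation gives
\begin{equation}\label{gauss}
|\mathrm{II}|^2+\Ric(\nu,\nu)=\tfrac12(R+|\mathrm{II}|^2+H^2)-K\geq\tfrac34H^2-K .
\end{equation}
If moreover $\Phi$ is affine near $\Vol(\Omega)$, the second variation formula yields
\begin{equation}\label{stab}
\int_{\partial\Omega}\big(|\nabla\varphi|^2+K\varphi^2\big)\geq\int_{\partial\Omega}\big(\tfrac34H^2-|\nabla h|\big)\varphi^2\qquad\text{for all }\varphi\in W^{1,2}(\partial\Omega).
\end{equation}

\section{Non-collapsing along stable spheres}

In this section, $\Omega\subset M$ is a bounded $\lambda$-minimizing set with smooth boundary, and $\Sigma$ is a component of $\partial\Omega$ diffeomorphic to $S^2$. We first describe $\Sigma$ at the points where $M$ is collapsed.

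\begin{lem}\label{neck}
There is $\epsilon=\epsilon(p)\in(0,1)$ such that the following holds. If $x\in\Sigma$ and $r:=\rho(x)<\epsilon\min\{1,\lambda^{-1}\}$, then there is a smooth $2$-bilipschitz embedding
\[
(\R/\ell\mathbb Z)\times[-2000r,2000r]\to\Sigma,\qquad r/3\leq\ell\leq8r,
\]
which sends $(0,0)$ to $x$, and on whose image $\rho\leq13r$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $\epsilon_i\to0$ and rescale them by $r_i^{-1}$. By Lemma \ref{blowup} and Theorem \ref{reg}, a subsequence converges to a $0$-minimizing set $\Omega_\infty$ in a flat manifold $X$. Let $S$ be the component of $\partial\Omega_\infty$ through $x_\infty$. It is a complete two-sided stable minimal surface, so its lifts to $\R^3$ are planes \cite{FCS80,Pog81}. If $S$ were compact, then $\Sigma_i$ would be a torus for large $i$. Thus $S$ is a flat plane or a flat cylinder.

Comparing $\Omega_\infty$ with $\Omega_\infty\setminus B(x_\infty,t)$ and averaging over $t\in[s,2s]$, we get
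\[
|S\cap B(x_\infty,s)|\leq s^{-1}\Vol B(x_\infty,2s).
\]
Since $S$ has infinite area, $X$ does not have linear volume growth. So its soul is a circle, and $X=\R^3/\langle\tau\rangle$ for a screw motion $\tau$ with some translation length $b>0$. The same inequality now shows that $S$ has at most linear area growth. Hence $S$ is a cylinder.

A plane $\Pi$ lifting $S$ is thus translated into itself by a power of $\tau$, so it is parallel to the axis of $\tau$. Since $S$ is embedded, $\tau\Pi$ is parallel to $\Pi$. Therefore $\tau$ has rotation angle $0$ or $\pi$, the map $\tau^2$ is a translation, and $S$ has circumference $b$ or $2b$. Every ball of radius $s$ in $X$ has volume at most $2\pi bs^2$, and the injectivity radius of $X$ is at least $b/2$. Lemma \ref{blowup} then gives $\frac13\leq b<4$. In particular, every ball of radius $13$ in $X$ has volume less than $\frac{2\pi}3\cdot13^3$. By the $C^1$-convergence of the boundaries, the conclusion holds for large $i$, a contradiction.
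\end{proof}

We call a point $x$ as in Lemma \ref{neck} \emph{thin}. For each thin point we fix a neck as in the lemma. Its middle circle $\gamma_x$ has length at most $16\rho(x)$.

\begin{lem}\label{caps}
If $x\in\Sigma$ is thin, then each of the two discs bounded by $\gamma_x$ in $\Sigma$ contains a point that is not thin. Consequently, there is $c_0=c_0(p)>0$ such that
\[
|\Sigma|\geq c_0\min\{1,\lambda^{-2}\}.
\]
\end{lem}

\begin{proof}
Suppose that one of the discs, $D$, consists of thin points. Among the discs $D'\subset D$ bounded by some $\gamma_y$, choose one whose area exceeds the infimum by less than $\frac1{12}\min_\Sigma\rho^2$. Put $r=\rho(y)$. One half of the neck at $y$ lies in $D'$, say the half of positive height. Let $z$ be a point of this neck at height $1000r$. Then $z$ is thin and $\gamma_z$ has length at most $208r$. So $\gamma_z$ lies in the disc obtained from $D'$ by removing the part of the neck with height in $[0,r]$, and it bounds a disc there. The removed part has area at least $r^2/12$, which contradicts the choice of $D'$.

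In particular $\Sigma$ always contains a point that is not thin, and the area bound follows from \eqref{density}.
\end{proof}

A stable sphere cannot have a very thin neck between two such points, unless its area is large.

\begin{prop}\label{spheres}
For each $A\geq1$ there is $\delta=\delta(p,A)\in(0,1)$ with the following property. Suppose that $\Omega$ is $\delta$-minimizing, that $|\Sigma|\leq A$, and that
\begin{equation}\label{almost}
\int_\Sigma\big(|\nabla\varphi|^2+K\varphi^2\big)\geq-\frac1{20\,\diam(\Sigma)^2}\int_\Sigma\varphi^2\qquad\text{for all }\varphi\in W^{1,2}(\Sigma),
\end{equation}
where the diameter is intrinsic. Then
\[
\min_\Sigma\rho\geq\delta,\qquad\diam(\Sigma)\leq\delta^{-1},\qquad\int_{\{d(\cdot,\Sigma)<1\}}|\Rm|^p\geq\delta .
\]
\end{prop}

\begin{proof}
We use the previous lemmas with $\lambda=1$. Let $r=\rho(x)$ be the minimum of $\rho$ on $\Sigma$. Placing disjoint balls along a minimizing geodesic of $\Sigma$ and using \eqref{density}, we get
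\begin{equation}\label{diam}
\diam(\Sigma)\leq CA/r .
\end{equation}
So the first two conclusions follow once we show that $r\geq c/A$. We may assume that $r<\epsilon/26$.

Let $t$ be the intrinsic distance to $\gamma_x$, and let $T$ be the minimum of $t$ on $\Sigma\cap\{\rho\geq\epsilon\}$. Since $\rho\leq13r$ on $\gamma_x$, we have $\epsilon/2\leq T\leq\diam(\Sigma)$. Let $N_t$ be the $t$-neighborhood of $\gamma_x$ in $\Sigma$, let $l(t)$ be the length of its boundary, and put $k(t)=\int_{N_t}K$. By the Fiala--Hartman theory of parallel curves \cite{Har64}, \cite[Chapter 4]{SST03}, the function $l$ is bounded and
\[
l'(t)\leq2\pi\chi(N_t)-k(t)
\]
in the sense of distributions. For $t<T$, the connected planar domain $N_t$ has at least two complementary components, by Lemma \ref{caps}. Hence $l'\leq-k$ on $(0,T)$. Also $l(0^+)\leq32r$.

Put $s=1-t/T$ and $\varphi=s_+^{3/4}$. Set $J=\int_0^Tl\,s^{-1/2}dt$. Then
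\[
\int_\Sigma|\nabla\varphi|^2=\frac{9J}{16T^2},\qquad\int_\Sigma\varphi^2\leq J,
\]
and integrating by parts,
\[
\int_\Sigma K\varphi^2=\frac3{2T}\int_0^Tk\,s^{1/2}dt\leq\frac{3\,l(0^+)}{2T}-\frac{3J}{4T^2}.
\]
Since $\frac34-\frac9{16}>\frac1{20}$, the assumption \eqref{almost} gives $J\leq CrT$.

On the other hand, take a shortest geodesic from $\gamma_x$ to $\{\rho\geq\epsilon\}$, and let $y$ be its point with $t=T-\epsilon/4$. The intrinsic ball of radius $\epsilon/4$ about $y$ has area at least $c$, by \eqref{density}, and $0<s\leq1/T$ on this ball. Hence $J\geq cT^{1/2}$. It follows that $r^2T\geq c$, and \eqref{diam} gives $r\geq c/A$.

Suppose now that the last conclusion fails along a sequence with $\delta_i\to0$. By what we just proved, \eqref{cg} applies with $Z_i=\Sigma_i$, and the limit $N$ is flat. By Theorem \ref{reg}, the $\Sigma_i$ subconverge to a minimal sphere in $N$. The developing map turns it into a closed immersed minimal surface in $\R^3$, which is impossible.
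\end{proof}

\section{Global non-collapsing}

In this section, $(M,g)$ satisfies the assumptions of Theorem \ref{main}, and $E$, $A_0$ are given by Theorem \ref{ds}. The next proposition is the key step, and it is where the absence of horizons is really used.

\begin{prop}\label{volume}
$\Vol(M\setminus E)\leq C$.
\end{prop}

\begin{proof}
Suppose that $V_i=\Vol(M_i\setminus E_i)\to\infty$ along a sequence. We pass to subsequences freely. Let $\delta=\delta(p,5A_0)$. We call a sphere in $M_i$ \emph{admissible} if it satisfies the assumptions of Proposition \ref{spheres} with $A=5A_0$, for some set $\Omega$.

\medskip
\noindent\emph{Step 1: construction of admissible spheres.}
Put $\lambda_i=2A_0/V_i$ and
\[
\Phi_i(v)=\min\{\lambda_iv,4A_0\},\qquad F_i(\Omega)=|\partial\Omega|-\Phi_i(\Vol(\Omega)).
\]
For large $i$, Lemma \ref{exist} applies to $\Phi_i$. Let $h\in C_c^\infty(M_i)$ satisfy $\int|h|\leq A_0$, and let $\Omega$ minimize $F_i(\Omega)-\int_\Omega h$. Comparison with the empty set gives $|\partial\Omega|\leq5A_0$. By \eqref{coarse}, $\Vol(\Omega)\leq V_i+C<2V_i$. So $\Phi_i$ is linear near $\Vol(\Omega)$, and \eqref{stab} holds.

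Let $\Omega_i$ be a minimizer for $h=0$. It is not empty, because $F_i(M_i\setminus E_i)\leq-A_0$. Its boundary has $H=\lambda_i>0$. Taking for $\varphi$ in \eqref{stab} the indicator function of a component, we see that every component of $\partial\Omega_i$ is a sphere. These spheres are admissible for large $i$.

\medskip
\noindent\emph{Step 2: the limit.}
Let $Z_i$ be the union of \emph{all} admissible spheres in $M_i$. By Proposition \ref{spheres}, at most $\delta^{-1}$ of them can have pairwise disjoint $1$-neighborhoods, and each has diameter at most $\delta^{-1}$. So $Z_i$ is covered by a bounded number of balls of bounded radius. Moreover $\rho\geq\delta$ on $Z_i$. We obtain $(N,g_\infty)$, $Z$ and $\psi_i$ as in \eqref{cg}. By Theorem \ref{reg}, the sets $\psi_i^{-1}(\Omega_i)$ converge to a $0$-minimizing set $\Omega_\infty\subset N$. Its boundary is a non-empty finite union of spheres contained in $Z$, and $|\partial\Omega_i|\to a:=|\partial\Omega_\infty|>0$.

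Fix a compact domain $N'\subset N$ containing $Z$ in its interior. Let $\mathcal C$ be the space of sets $G\subset N$ of finite perimeter which agree with $\Omega_\infty$ outside $N'$, with the $L^1$-distance. For large $i$, the sets $\psi_i^{-1}(\Omega_i)$ and $\Omega_\infty$ agree near $\partial N'$, since neither has any boundary there. We transplant $G\in\mathcal C$ to $M_i$ by setting
\[
G^i=(\Omega_i\setminus\psi_i(N'))\cup\psi_i(G\cap N').
\]
The volumes of $G^i$ and $\Omega_i$ differ by a bounded amount, and $\lambda_i\to0$. Hence
\begin{equation}\label{transplant}
F_i(G^i)-\min F_i\to|\partial G|-a .
\end{equation}

Every $G\in\mathcal C$ has $|\partial G|\geq a$. Let $\mathcal M\subset\mathcal C$ be the subset where equality holds. Its elements are $0$-minimizing in all of $N$, because $\Omega_\infty$ is. By Theorem \ref{reg}, $\mathcal M$ is compact, and the topological type of $\partial G$ is locally constant on $\mathcal M$. So
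\[
\mathcal S=\{G\in\mathcal M:\ \text{every component of }\partial G\text{ is a sphere}\}
\]
is open and closed in $\mathcal M$. It contains $\Omega_\infty$.

\medskip
\noindent\emph{Step 3: $\partial G\subset Z$ for every $G\in\mathcal S$.}
Let $d$ be the largest intrinsic diameter of a component of $\partial G$. Choose a compactly supported Lipschitz function $h$ on $N$, with $h\geq0$ on $G$ and $h\leq0$ outside $G$, which has no zero in $U\setminus\partial G$ for some neighborhood $U$ of $\partial G$. After multiplying $h$ by a small constant, we have
\[
\sup|h|<\delta/2,\qquad\int|h|<A_0,\qquad\|\nabla h\|_\infty<(40d^2)^{-1}.
\]
Choose smooth functions $h_i$ on $M_i$ with the same bounds, supported in the image of a fixed compact set, such that $h_i\circ\psi_i\to h$ uniformly. Let $\Omega_i'$ minimize $F_i(\Omega)-\int_\Omega h_i$. By \eqref{transplant},
\[
\int_{G^i}h_i-\int_{\Omega_i'}h_i\leq F_i(G^i)-F_i(\Omega_i')\leq o(1).
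\]
In view of the sign of $h$, this says that the integral of $|h|$ over $G\triangle\psi_i^{-1}(\Omega_i')$ tends to $0$. So $\psi_i^{-1}(\Omega_i')\to G$ in $L^1_{loc}(U)$. By Theorem \ref{reg}, each component of $\partial G$ is a $C^1$-limit of spherical components of $\partial\Omega_i'$. By Step 1 and the bounds on $h_i$, these spheres are admissible for large $i$. They therefore lie in $\psi_i(Z)$, which proves the claim.

\medskip
\noindent\emph{Step 4: construction of a horizon.}
Choose $\beta>0$ smaller than the distance from $\mathcal S$ to $\mathcal M\setminus\mathcal S$. Let $G_i$ minimize the perimeter for the metric $\psi_i^*g_i$, among the elements of $\mathcal C$ at distance at most $\beta$ from $\mathcal S$. Since $\Omega_\infty$ is a competitor, the $G_i$ subconverge to some $G\in\mathcal M$. By the choice of $\beta$, we have $G\in\mathcal S$.

For large $i$, the set $G_i$ is thus within $\beta/2$ of $\mathcal S$. So it is $0$-minimizing for $\psi_i^*g_i$ in every ball of volume less than $\beta/2$ contained in the interior of $N'$. By Step 3, $\partial G$ is a non-empty compact surface in that interior. By Theorem \ref{reg}, the part of $\partial G_i$ near $\partial G$ is a closed surface. Its image under $\psi_i$ is locally area minimizing, so it is a closed embedded minimal surface in $M_i$. This is a contradiction.
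\end{proof}

By Proposition \ref{volume} and \eqref{coarse}, every set of finite volume satisfies
\begin{equation}\label{iso}
\Vol(\Omega)\leq C(1+|\partial\Omega|)^{3/2}.
\end{equation}
This inequality says nothing about small scales. The scalar curvature lets us pass from large scales to small ones.

\begin{prop}\label{noncollapse}
$\rho\geq c$ on $M$.
\end{prop}

\begin{proof}
By \eqref{iso}, there is $V=V(p,m_0)$ such that $|\partial\Omega|\leq1$ implies $\Vol(\Omega)<V$ for bounded sets $\Omega$. Fix $\eta\in(0,1)$ with $\eta^3<c_0$, where $c_0$ is given by Lemma \ref{caps}. Suppose that $r_i=\rho(x_i)\to0$ for some points $x_i\in M_i$. Define
\[
\Phi_i(v)=\eta\,r_i^{1/5}\Big(\big(\min\{v,V\}+r_i^3\big)^{3/5}-r_i^{9/5}\Big).
\]
This function is concave and non-decreasing, and $\sup\Phi_i\to0$. Moreover,
\[
\Phi_i(v)\leq\eta\min\{r_i^{-1}v,\ r_i^{1/5}v^{3/5}\}\leq\eta v^{2/3}.
\]
By Lemma \ref{exist}, there is a minimizer $\Omega_i$ of $|\partial\Omega|-\Phi_i(\Vol(\Omega))$.

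Let $X$ be the flat limit in Lemma \ref{blowup}. The tube of radius $s$ about its soul has boundary area and volume proportional to $s$ and $s^2$, or to $1$ and $s$. So a large tube $G$ satisfies $|\partial G|<\eta((\Vol(G)+1)^{3/5}-1)$. Transplanting $G$ to $M_i$ at scale $r_i$, we see that the minimum is negative for large $i$. With $v_i=\Vol(\Omega_i)$, we thus have
\[
0<|\partial\Omega_i|<\Phi_i(v_i)\to0,\qquad 0<v_i<V .
\]
In particular $\partial\Omega_i$ is smooth, with $H=\Phi_i'(v_i)$.

Put $\lambda_i=\Phi_i(v_i)/v_i$. By concavity and monotonicity, $\Phi_i(v_i)-\Phi_i(v)\leq\lambda_i|v_i-v|$ for all $v\geq0$. So $\Omega_i$ is $\lambda_i$-minimizing, and
\[
\lambda_i^2|\partial\Omega_i|\leq\Phi_i(v_i)^3v_i^{-2}\leq\eta^3<c_0 .
\]
By Lemma \ref{caps}, no component of $\partial\Omega_i$ is a sphere when $i$ is large. Hence $\int_{\partial\Omega_i}K\leq0$.

Let $a(v)$ be the area of the surface parallel to $\partial\Omega_i$ that encloses volume $v$. Then $a-\Phi_i$ has a minimum at $v_i$. By the second variation formula and \eqref{gauss},
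\[
\Phi_i''(v_i)\leq a''(v_i)=-\frac1{|\partial\Omega_i|^2}\int_{\partial\Omega_i}\big(|\mathrm{II}|^2+\Ric(\nu,\nu)\big)\leq-\frac{3\,\Phi_i'(v_i)^2}{4|\partial\Omega_i|}.
\]
Write $y=v_i+r_i^3$ and $Q=\eta r_i^{1/5}y^{3/5}$, so that $Q>|\partial\Omega_i|$. The left-hand side equals $-\frac{24}{100}Qy^{-2}$, while the right-hand side is less than $-\frac{27}{100}Qy^{-2}$. This is a contradiction.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
The lower bound on the harmonic radius follows from Proposition \ref{noncollapse}. We construct $\phi$ from the map $\uu$ of Theorem \ref{ds}.

We first bound $\nabla\uu$. The function $f=|\nabla u^k|^{1/2}$ satisfies $\int_M|\nabla f|^2\leq4\pi m_0$, and $f\leq2$ on $E$. Starting from any point, follow a ray with a chain of overlapping harmonic charts of a fixed size. By Proposition \ref{volume}, after at most $C$ steps we reach a chart which has half of its volume in $E$. The Poincar\'e inequality along this chain bounds $\int f^2=\int|\nabla u^k|$ on the first chart. In harmonic coordinates we have $g^{ij}\partial_i\partial_ju^k=0$, with coefficients bounded in $C^\alpha$. By the Schauder estimates, $\nabla\uu$ is uniformly bounded and uniformly H\"older continuous on $M$.

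Let $Y$ be the set of points where $d\uu$ is not $2$-bilipschitz. By the H\"older estimate and Theorem \ref{ds}(2), the ball $B(y,c)$ is disjoint from $E$ for every $y\in Y$. By Propositions \ref{volume} and \ref{noncollapse}, $Y$ is covered by at most $C$ unit balls. Since $\uu$ is $C$-Lipschitz, $\uu(Y)$ is covered by at most $C$ closed Euclidean balls $D_j$ with radii in $[1,C]$. After merging balls a bounded number of times, we may assume that the concentric balls $5D_j$ are pairwise disjoint.

Over the connected set $\R^3\setminus\bigcup_jD_j$, the map $\uu$ is a proper local diffeomorphism, and hence a covering. It has one sheet, because $M\setminus E$ is bounded and $\uu|_E$ is injective. So $\uu$ is a $2$-bilipschitz diffeomorphism over this set.

Let $D$ be one of the $D_j$, and put $P=\uu^{-1}(4D)$. It remains to find a $C$-bilipschitz diffeomorphism $P\to4D$ which agrees with $\uu$ near $\partial P$. The domain $P$ is compact and bounded by a sphere in $M\cong\R^3$, so it is a ball by Alexander's theorem. Since diffeomorphisms of $S^2$ extend to the ball \cite{Sma59}, there is \emph{some} diffeomorphism $P\to4D$ which agrees with $\uu$ near $\partial P$. Also, $\partial P$ has bounded area and diameter. So $P$ has bounded volume by \eqref{iso}, and bounded diameter by Proposition \ref{noncollapse}.

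Suppose that the best bilipschitz constant tends to infinity along a sequence $(M_i,\uu_i,D_i,P_i)$. After a translation and a bounded rescaling, $D_i=D$ is the unit ball. Apply \eqref{cg} to the $10$-neighborhoods of the $P_i$. The maps $\uu_i\circ\psi_i$ subconverge in $C^1$. So the embeddings $\psi_i^{-1}\circ\uu_i^{-1}$ of a fixed shell around $\partial(4D)$ converge in $C^1$ to an embedding. After composing the $\psi_i$ with $C^1$-diffeomorphisms that tend to the identity, we may assume that on a smaller shell these embeddings do not depend on $i$. Then $\psi_i^{-1}(P_i)$ does not depend on $i$ either. For a fixed large $j$ and all $i\geq j$, the map $\psi_j\circ\psi_i^{-1}:P_i\to P_j$ is $2$-bilipschitz, and it equals $\uu_j^{-1}\circ\uu_i$ near $\partial P_i$. Smooth it, and compose it with one fixed diffeomorphism $P_j\to4D$ that agrees with $\uu_j$ near $\partial P_j$. This gives a bound independent of $i$, a contradiction.
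\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $m$ be the mass of the chosen end, and let $\Sigma_0$ be a boundary component of its exterior region. Let $\Sigma_t$ be the weak inverse mean curvature flow starting from $\Sigma_0$, which jumps over the other boundary components as in \cite[Section 6]{HI01}. Set $w(t)=\frac1{16\pi}\int_{\Sigma_t}H^2$. We use the following facts from \cite[Sections 4--7]{HI01}. For the comparison with $m$ in (iii) under the decay rate $\sigma>\frac12$, see \cite{BFM25}.
\begin{itemize}
\item[(i)] For almost every $t$, the surface $\Sigma_t$ is connected and of class $C^1\cap W^{2,2}$, it satisfies the Gauss--Bonnet formula, and $H>0$ almost everywhere on it. For $f\geq0$, the coarea formula gives $\int_{M_{ext}}f\geq\int_0^\infty\int_{\Sigma_t}f/H\,dt$.
\item[(ii)] We have $w(0)=0$, and for $0\leq t_1<t_2$,
\[
16\pi\big(w(t_2)-w(t_1)\big)\leq\int_{t_1}^{t_2}\Big(4\pi\chi(\Sigma_t)-8\pi w-\int_{\Sigma_t}R\Big)dt .
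\]
\item[(iii)] The Hawking mass $(|\Sigma_t|/16\pi)^{1/2}(1-w)$ is positive, non-decreasing and at most $m$. Also $|\Sigma_t|=e^t|\Sigma_0|$ for small $t$, and $|\Sigma_t|\to\infty$.
\end{itemize}
Let $\bar w(t)=\sup_{[0,t]}w$. By (ii) and (iii), $\bar w$ is Lipschitz and increases from $0$ to $1$. If $w(t)<\bar w(t)$, then (ii) shows that $\bar w$ is constant just after $t$. So at almost every $t$ with $\bar w'(t)>0$, we have $w=\bar w$, the surface $\Sigma_t$ is a sphere, and
\begin{equation}\label{wprime}
2\bar w'\leq(1-w)(1-\theta),\qquad\text{where }\ \theta:=\frac1{8\pi(1-w)}\int_{\Sigma_t}R\in[0,1).
\end{equation}

Fix such a time. Let $K_{ij}$ be the sectional curvatures of $M$ in an orthonormal frame with $e_1,e_2$ tangent to $\Sigma_t$. By the Cauchy--Schwarz inequality,
\[
K_{12}-\frac R6=\frac{2K_{12}-K_{13}-K_{23}}3\leq\frac{|\Rm|}{\sqrt6}.
\]
Since $\det\mathrm{II}\leq H^2/4$, the Gauss--Bonnet formula gives $\int_{\Sigma_t}K_{12}\geq4\pi(1-w)$. Therefore
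\[
\int_{\Sigma_t}|\Rm|\geq4\sqrt6\,\pi(1-w)(1-\theta/3).
\]
Because $p\leq3$, we have $(1-\theta/3)^p\geq1-\theta$. So by \eqref{wprime},
\[
\Big(\int_{\Sigma_t}|\Rm|\Big)^p\geq2(4\sqrt6\,\pi)^p(1-w)^{p-1}\bar w' .
\]
Because $p\geq\frac32$, H\"older's inequality gives
\[
\Big(\int_{\Sigma_t}|\Rm|\Big)^p\leq(16\pi w)^{1/2}\,|\Sigma_t|^{p-\frac32}\int_{\Sigma_t}\frac{|\Rm|^p}H .
\]
Finally, $|\Sigma_t|\leq16\pi m^2(1-w)^{-2}$ by (iii). Combining the last three inequalities, we obtain
\[
m^{2p-3}\int_{\Sigma_t}\frac{|\Rm|^p}H\geq32\pi\Big(\frac38\Big)^{p/2}\,\bar w^{-1/2}(1-\bar w)^{3p-4}\,\bar w' .
\]
Integrating in $t$ and using (i) proves the inequality, with $M_{ext}$ in place of $M$.

In the Schwarzschild metric with area radius $r$, we have $|\Rm|^2=24m^2r^{-6}$, and the volume element is $4\pi r^2(1-2m/r)^{-1/2}dr$. The substitution $w=1-2m/r$ shows that equality holds for the $\R P^3$-geon.

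Conversely, suppose that $p>\frac32$ and that equality holds. Then the Hawking mass equals $m$ at almost every time with $\bar w'>0$. Such times have positive measure in every interval $(0,t)$, since $w>0$ almost everywhere by (i). Hence $|\Sigma_0|=16\pi m^2$, and the Hawking mass is constant. By \cite[Section 8]{HI01}, $M_{ext}$ is the Schwarzschild exterior. Equality also forces $\Rm=0$ outside the image of $M_{ext}$ in $M$, while $\Rm\neq0$ on that image. So the image is open and closed, and it is all of $M$. Thus $M$ is obtained from $M_{ext}$ by gluing the round horizon to itself by a free isometric involution. This involution is the antipodal map, and $M$ is the $\R P^3$-geon.
\end{proof}

\end{document}
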